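\documentclass[11pt,oneside]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\cH}{\mathcal H}
\newcommand{\cG}{\mathcal G}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cK}{\mathcal K}
\newcommand{\eps}{\varepsilon}
\newcommand{\Err}{\mathrm{Err}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
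\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\begin{document}
\title{White noise restores the essential self-adjointness of superquadratic
Schr\"odinger operators in the full space}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The operator $-\Delta-|x|^\alpha$ is essentially self-adjoint only for
$\alpha\le2$. We prove that on $\R^3$ the addition of an arbitrarily weak
renormalized white noise potential makes it almost surely essentially
self-adjoint for every $\alpha<4$.
\end{abstract}
\tableofcontents

\section{Introduction}

The purpose of this paper is to prove that the Anderson Hamiltonian
\begin{equation}\label{eq:op}
 -\Delta+g\xi+\infty-|x|^\alpha,\qquad x\in\R^3,
\end{equation}
is almost surely essentially self-adjoint for every $g\neq0$ and every
$0<\alpha<4$. Here $\xi$ is the Gaussian white noise and $\infty$ stands for
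the usual renormalization. The precise statement, which allows more general
potentials, is Theorem~\ref{thm:main}.

The statement is false without the noise as soon as $\alpha>2$
\cite[Theorem X.9]{RS}. A particle then reaches infinity in finite time, and the
dynamics depends on a boundary condition there. Adding a bounded potential,
random or not, does not change the deficiency indices. Thus in the range
$2<\alpha<4$ the white noise turns a Schr\"odinger equation with many unitary
evolutions into one with a single evolution.

The exponent $4$ has the following heuristic explanation. A particle of bounded
energy at distance $r$ from the origin has momentum $k\approx r^{\alpha/2}$. It
crosses a dyadic shell in time $r/k$, and these times are summable when
$\alpha>2$. White noise fluctuates at every wavelength, and in three dimensions
it scatters at a rate proportional to $g^2k$. The mean free path therefore stays
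bounded however fast the particle moves. The motion becomes a diffusion with
coefficient of order $k$, and the crossing time becomes $r^2/k$. These times are
summable only when $\alpha>4$. This suggests that our range is optimal up to its
endpoint, but we prove nothing for $\alpha\ge4$.

The Anderson Hamiltonian was constructed in finite volume in
\cite{AC,Lab,GUZ,MvZ,MO}, among other works. On $\R^2$, Ugurcan \cite{Ug}
obtained essential self-adjointness from the Faris--Lavine theorem \cite{FL},
and Ueki \cite{Ue} gave another construction. Hsu and Labb\'e \cite{HsL}
constructed the operator on $\R^2$ and $\R^3$ from the parabolic Anderson model.
In all these works the noise is an obstacle, which is overcome because it grows
slowly. The Faris--Lavine commutator estimate compares the motion with ballistic
motion, and so it stops at quadratic potentials. Rauch and Reed \cite{RR}
designed one-dimensional potentials that are quantum mechanically complete and
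classically incomplete. We know of no earlier result in which a stationary noise
raises the quadratic threshold.

Diffusion beyond the kinetic time was first established by Erd\H os, Salmhofer
and Yau \cite{ESY}, for regular potentials of strength $\lambda$ and times
$\lambda^{-2-c}$ with a small $c$. Black, Drogin and Hern\'andez \cite{BDH} gave
a proof on the lattice by self-consistent equations. The recent preprints
\cite{OAI,QD} announce absolutely continuous spectrum and diffusion at fixed weak
disorder on the lattice; we do not use them. After rescaling, \eqref{eq:op}
requires a diffusive bound up to times $\lambda^{-4+\theta}$ for every
$\theta>0$, for a renormalized potential in an inhomogeneous background.

Our strategy is the following. In Section~\ref{sec:anderson} we define the
operator by the exponential transform of \cite{HaL}. We then remove the
renormalization from the problem by passing to a bounded operator, which is a
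polynomial in the noise. In Section~\ref{sec:diff} we prove that the resolvent
of this operator has diffusive range. We switch the noise on by a Brownian flow
and switch off a matching absorption at the same time. This idea comes from
random matrix theory \cite{vSW,DY,YY}, as does the alternation of flow steps with
improvement steps \cite{CEH}. The improvement step rests on an $L^4$ bound for
the Green function, in the spirit of the $L^p$ bounds of \cite{BDH}. It also
uses a form of Fick's law, obtained from the first two velocity moments of the
equation, which plays the role of the diffusion equation of \cite{EKYY}. In
Section~\ref{sec:sa} we deduce that a deficiency vector carries too little flux
through large shells, and therefore vanishes.

\medskip
\noindent\textbf{Notation:} We put $(f,h)=\int fh$ and
$\ip fh=(\bar f,h)$, and $\|\cdot\|$ is the norm of $L^2(\R^3)$ or the operator
norm. We write $B(r)=B(0,r)$, and $\one_x$ for the indicator of $B(x,1)$. The
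operator $R_0=(1-\Delta)^{-1}$ has the kernel
$e_w(x)=e^{-|x-w|}/(4\pi|x-w|)$. The local norm at $w$ is
\[
 [v]_w=\|e^{-|\cdot-w|/4}v\| .
\]
If $\log f$ is $\frac1{10}$-Lipschitz, then
$\int f(w)[v]_w^2\,dw\asymp\int f|v|^2$. An operator $A$ is \emph{local of size}
$c$ if $\|e^\zeta Ae^{-\zeta}\|\le c$ for all bounded real $\frac13$-Lipschitz
$\zeta$. In that case $[Av]_w\le c[v]_w$. An operator $K$ is \emph{centered at
$w$ of size} $c$ if $e^{|\cdot-w|/3}Ke^{|\cdot-w|/3}$ has Hilbert--Schmidt norm
at most $c$.

As $\lambda\to0$, an event holds \emph{with overwhelming probability} (w.o.p.)
if its complement has probability $O(\lambda^n)$ for every $n$. We write
$X\prec Y$ if $|X|\le\lambda^{-\gamma}Y$ w.o.p.\ for every $\gamma>0$, uniformly
in the parameters. We call $X$ \emph{negligible} if $X\prec\lambda^n$ for every
$n$. The letter $\gamma$ always denotes an arbitrarily small positive exponent.
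Finally, $D$ is the Malliavin derivative, $\delta$ is the Skorokhod integral and
$\|\cdot\|_p$ is the norm of $L^p(\Omega)$; see Appendix~\ref{app:tools}.

\section{Anderson Hamiltonian on the full space $\R^3$}\label{sec:anderson}

We first define the operator and state the main result. Let $\xi$ be the real
white noise on $\R^3$. Let $\xi_\eps=\xi*\rho_\eps$, where $\rho$ is a smooth,
radial, compactly supported mollifier. Define
\begin{gather*}
 c_\eps=\E[\xi_\eps R_0\xi_\eps],\qquad X_\eps=-R_0\xi_\eps,\qquad
 Y_\eps=R_0(|\nabla X_\eps|^2-c_\eps),\qquad c_\eps'=\E|\nabla Y_\eps|^2,\\
 Z_\eps=\nabla X_\eps\cdot\nabla Y_\eps,\qquad
 Z_\eps'=|\nabla Y_\eps|^2-c'_\eps,\qquad
 H_{g,\eps}=-\Delta+g\xi_\eps+g^2c_\eps+g^4c_\eps' .
\end{gather*}
One has $c_\eps=c_1/\eps-1/4\pi+o(1)$ and $c'_\eps=c_2\log(1/\eps)+O(1)$. We use
the standard convergence of the enhanced noise, in which $\circ$ is the resonant
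product.

\begin{proposition}[\cite{GUZ}; see \cite{MZ} for the full space]\label{prop:noise}
On every ball, the stationary fields
$(X_\eps,Y_\eps,Z_\eps,Z'_\eps,X_\eps\circ Z_\eps)$ converge in
$\cC^{1/2-\gamma}\times\cC^{1-\gamma}\times\cC^{-1/2-\gamma}\times
\cC^{-\gamma}\times\cC^{-\gamma}$, in $L^p(\Omega)$ for all $p<\infty$.
\end{proposition}

In \cite{GUZ} the last component appears as $\nabla X\circ\nabla R_0Z$. The two
versions are related by
$X\circ Z=X\circ R_0Z-\dv(X\circ\nabla R_0Z)+\nabla X\circ\nabla R_0Z$.

With $W_\eps=gX_\eps+g^2Y_\eps$, a direct computation gives
\[
 e^{W_\eps}H_{g,\eps}e^{W_\eps}\phi
 =-\dv(e^{2W_\eps}\nabla\phi)
 -e^{2W_\eps}(W_\eps+2g^3Z_\eps+g^4Z_\eps')\phi=:\cL_\eps\phi .
\]
By Lemma~\ref{lem:product} the zeroth order coefficient converges in
$\cC^{-3/5}_{\rm loc}$. Hence $\cL_\eps$ has a limit
$\cL:H^1_{\rm loc}\to H^{-1}_{\rm loc}$.

\begin{definition}
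Let $\cD_{\rm loc}=\{e^W\phi:\phi\in H^1_{\rm loc},\ \cL\phi\in L^2_{\rm loc}\}$
and $H_g(e^W\phi)=e^{-W}\cL\phi$. Let $\cD_c$ be the space of compactly
supported elements of $\cD_{\rm loc}$.
\end{definition}

\begin{theorem}\label{thm:main}
Let $g\ne0$ and $0<\alpha<4$. Let $U:\R^3\to\R$ be locally bounded. Assume that
outside a compact set $U$ is smooth and satisfies
\[
 C^{-1}|x|^\alpha\le-U(x)\le C|x|^\alpha,\qquad
 |\partial^\beta U(x)|\le C_\beta|x|^{\alpha-|\beta|}\quad\text{for all }\beta .
\]
Then, almost surely, $H_g+U$ is densely defined and essentially self-adjoint on
$\cD_c$. The domain of its closure is
$\{u\in L^2\cap\cD_{\rm loc}:(H_g+U)u\in L^2\}$.
\end{theorem}

Convergence on a core implies strong resolvent convergence
\cite[Section VIII.7]{RS}. This gives the following consequence.

\begin{corollary}
Almost surely the following holds. Let $A_n$ be any self-adjoint operators on
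$L^2(\R^3)$ that agree with $H_g+U$ on the elements of $\cD_c$ supported in
$B(n)$. Then $e^{-itA_n}$ converges strongly to $e^{-it(H_g+U)}$ for every $t$.
\end{corollary}

\subsection{The adjoint and the scaling}

\begin{lemma}\label{lem:local}
\begin{enumerate}
\item[(i)] Almost surely, $H_g+U$ is densely defined and symmetric on $\cD_c$.
Its adjoint is $H_g+U$ on $\{u\in L^2\cap\cD_{\rm loc}:(H_g+U)u\in L^2\}$.
\item[(ii)] Let $k\ge1$ and $\lambda=gk^{-1/2}$. Let $H_\lambda$ be built from
the white noise $k^{-3/2}\xi(\cdot/k)$. There is a constant $d_k=O(\lambda^2)$
such that, almost surely, for all $u\in\cD_{\rm loc}$,
\[
 k^{-2}(H_gu)(\cdot/k)=(H_\lambda+d_k)\big(u(\cdot/k)\big).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
On a ball, multiplication by an element of $\cC^{-3/5}$ maps $H^{4/5}$ to
$H^{-4/5}$. Hence $\cL+Ce^{2W}$ is coercive on $H^1_0$ for large $C$, and
Caccioppoli's inequality holds for $\cL$. Both facts hold uniformly for
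$\cL_\eps$ along an almost surely convergent subsequence.

(i) Integration by parts gives the symmetry and one inclusion. Conversely, let
$u,f\in L^2_{\rm loc}$ satisfy $\ip u{H_g\psi}=\ip f\psi$ for all
$\psi\in\cD_c$. Take balls $B\Subset B'$, and let $R$ be the Dirichlet inverse
of $H_g+C$ on $B'$. Let $\mathcal N$ be the closure in $L^2(B)$ of
$\{(Rh)|_B:h\in L^2(B'\setminus B)\}$. By Caccioppoli's inequality, the elements
of $\mathcal N$ solve $(H_g+C)v=0$ in $B$.

If $h\in L^2(B)$ is orthogonal to $\mathcal N$, then $Rh$ vanishes outside $B$,
so $Rh\in\cD_c$. Therefore $\ip uh=\ip{f+Cu}{Rh}$. It follows that
$u-R(f+Cu)\in\mathcal N$ on $B$. Thus $u\in\cD_{\rm loc}$ and $H_gu=f$. The case
$u=0$ proves that $\cD_c$ is dense. Since $U$ is locally bounded, (i) follows.

(ii) We have $H_gu=f$ if and only if, on every ball, $(u,f)$ is the $L^2$ limit
of pairs $(u_\eps,H_{g,\eps}u_\eps)$ along the subsequence. One direction is
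Caccioppoli's inequality. For the other, solve the Dirichlet problem for
$\cL_\eps+Ce^{2W_\eps}$ with the boundary values of $e^{-W}u$. The claimed
identity holds for $H_{g,\eps}$ and $H_{\lambda,k\eps}$, with the constant
\[
 k^{-2}(g^2c_\eps+g^4c'_\eps)-\lambda^2c_{k\eps}-\lambda^4c'_{k\eps}
 =O(\lambda^2)\qquad(\eps\to0).
\]
We pass to the limit along a further subsequence.
\end{proof}

\subsection{Polynomial expansion of the resolvent}

Let $\lambda^{-3}\le N\le\lambda^{-C_0}$. Let $\chi=\chi_0(\cdot/N)$, where
$0\le\chi_0\le1$ is smooth, equals $1$ on $B(10)$ and is supported in $B(11)$.

\begin{lemma}\label{lem:expand}
There are random operators $R_1,\dots,R_5$ with real symmetric kernels, which do
not depend on $\lambda$ and have the following properties.
\begin{enumerate}
\item[(i)] $R_j$ is a polynomial of degree at most $j$ in $\xi$. Moreover
$\|R_j\one_y\|_{L^2\to C(B(x,1))}\le\Theta_ye^{-|x-y|/2}$, where $\Theta_y$ has
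all moments bounded uniformly in $y$.
\item[(ii)] $\E R_1=\E R_2=0$, and
$D_wR_j=-\sum_{i+l=j-1}R_i(w,\cdot)\otimes R_l(w,\cdot)$.
\item[(iii)] Put $V=-\sum_{j=1}^5\lambda^jR_j$. W.o.p., for all
$u\in\cD_{\rm loc}$ and $v=\one_{B(20N)}(1+H_\lambda)u$,
\[
 \|u-(R_0-\chi V\chi)v\|_{L^2(B(9N))}
 \le\lambda^5\big(\|u\|_{L^2(B(20N))}+\|v\|\big).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\cB=1-\Delta-\cL-e^{2W}$ and expand it formally as
$\sum_{j\ge1}\lambda^j\cB_j$. The equation $(1+H_\lambda)u=v$ reads
$(1-\Delta)\phi=e^Wv+\cB\phi$. We define $R_j$ as the coefficient of $\lambda^j$
in the formal series
\[
 e^W\sum_{n\ge0}(R_0\cB)^nR_0e^W .
\]
By Lemma~\ref{lem:product}, $\cB_j$ maps $W^{1,4}$ to $W^{-1,4}$ locally. Its
norm near $x$ is at most $\Theta_y(1+|x-y|)$, by stationarity and the finiteness
of all moments. The operator $R_0$ maps both $L^2$ and $W^{-1,4}$ into
$W^{1,4}\subset\cC^{1/4}$, also with weights $e^{t|x-y|}$ for $|t|\le\frac34$.
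This gives (i).

The same bounds show that $R_j$ is the limit of its mollified version
$R_{j,\eps}$. The latter is the $j$-th coefficient of the Born series of
$(1+H_{\lambda,\eps})^{-1}$. Differentiating that series and using that $D$ is
closed gives the formula for $D_wR_j$. Clearly $\E R_1=0$. Next,
$\E R_{2,\eps}=R_0(A_\eps-c_\eps)R_0$, where $A_\eps$ is convolution with
$(\rho_\eps*\rho_\eps)e_0$. This kernel is even, has integral $c_\eps$ and has
second moment $O(\eps)$. Hence $\E R_2=0$.

For (iii), the norms of the enhanced noise on all unit balls in $B(21N)$ are
$\prec1$. On $B(20N)$ we therefore have
$\|\cB-\sum_{j\le5}\lambda^j\cB_j\|_{H^1\to H^{-1}}\prec\lambda^6$ and
$\|\cB_j\|_{H^1\to H^{-1}}\prec1$, and the same holds for the Taylor expansion
of $e^W$ in $L^\infty$. Let $\zeta$ be a smooth cutoff equal to $1$ on $B(15N)$
and supported in $B(16N)$. Then
\[
 \zeta\phi=R_0\zeta e^Wv+R_0h+R_0\cB\zeta\phi ,
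\]
where $h$ is supported in $\supp\nabla\zeta$. By Caccioppoli's inequality,
$\|h\|_{H^{-1}}+\|\zeta\phi\|_{H^1}\lesssim\|u\|_{L^2(B(20N))}+\|v\|$. Iterate
this identity six times, with $\cB$ cut off smoothly outside $B(17N)$. The terms
containing $h$, and the errors made by changing the cutoffs, are exponentially
small in $N$ on $B(9N)$. What remains is $(R_0-\chi V\chi)v$, with an error
$\prec\lambda^6(\|u\|_{L^2(B(20N))}+\|v\|)$.
\end{proof}

\section{Diffusive range of the resolvent}\label{sec:diff}

Section~\ref{sec:anderson} gives a polynomial approximation $R_0-V$ of
$(1+H_\lambda)^{-1}$. With $v=(1+H_\lambda)u$, the equation
$H_\lambda u=\kappa^2u$ becomes $\big((1+\kappa^2)^{-1}-R_0+V\big)v\approx0$. We
now study this bounded operator. Fix $\theta\in(0,1)$ and put
\[
 \ell=\lambda^{-2},\qquad\eta=\lambda^{4-\theta},\qquad
 L=(\ell/\eta)^{1/2}=\lambda^{-3+\theta/2},\qquad\tau=\theta/100 .
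\]
Here $\ell$ is the mean free path, and $L$ is the distance covered by diffusion
in time $1/\eta$. Let $\kappa$ be a function on $\R^3$ with
\begin{equation}\label{eq:kappa}
 C^{-1}\le\kappa\le C,\qquad|\partial^\beta\kappa|\le C_\beta N^{-|\beta|}.
\end{equation}
Put $b=1+\kappa^2$, $a=1/b$ and $m=(1+i\kappa)/4\pi$. Define
\[
 \cH=a-R_0+\chi V\chi-\lambda^2R_0(1-\chi^4)mR_0,\qquad\cG=(\cH-i\eta)^{-1}.
\]
The last term of $\cH$ replaces the missing noise by its average effect. The
main result of this section is the following.

\begin{theorem}\label{thm:range}
For every $\gamma>0$, the norm
$\|\one_{\{|\cdot-y|>\lambda^{-\gamma}L\}}\,\cG\,\one_y\|$ is negligible,
uniformly in $y$.
\end{theorem}

\subsection{The interpolation and basic estimates}

Let $(\xi_s)_{0\le s\le1}$ be a cylindrical Brownian motion with $\xi_1=\xi$ and
filtration $(\mathcal F_s)$. Define
\begin{gather*}
 V_s=\chi\big(\E[V|\mathcal F_s]-(1-s)\E V\big)\chi,\qquad
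 \Sigma_s=V_s+s\lambda^2R_0\chi^4mR_0,\\
 \cH_s=a-R_0-\lambda^2R_0mR_0+\Sigma_s,\qquad\cG_s=(\cH_s-i\eta)^{-1},\qquad
 \eta_s=\eta+\lambda^2(1-s).
\end{gather*}
Then $\cG_0$ is deterministic and $\cG_1=\cG$. All these operators are equal to
their transposes, and $\|\cG_s\|\le1/\eta$ since $\Im\cH_s\le0$. We put
\[
 v_y=\cG_se_y,\qquad\psi_y=\cG_0e_y,\qquad\Gamma_s(x,y)=(e_x,v_y),\qquad
 \Gamma'=\Gamma_s-\Gamma_0 .
\]
Thus $\Gamma_s$ is the kernel of $R_0\cG_sR_0$. We often drop the index $s$. The
two quantities to be controlled are
\[
 \Lambda=\sup_{x,y}|\Gamma'(x,y)|,\qquad Q=\sup_y\int|\Gamma'(x,y)|^4\,dx .
\]
The following deterministic lemma is proved in Appendix~\ref{app:wkb}.

\begin{lemma}\label{lem:det}
Write $r=|x-y|$. There is $c>0$ such that the following hold for small $\lambda$.
\begin{enumerate}
\item[(i)] $\|e^\zeta\cG_0e^{-\zeta}\|\lesssim\ell$ for bounded
$(c/\ell)$-Lipschitz $\zeta$, and $\|e^{cr/\ell}\psi_y\|\lesssim\lambda^{-1}$.
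\item[(ii)] $|\Gamma_0(x,y)|\lesssim(1+r)^{-1}+|E_y(x)|$, where
$\|E_y\|_{L^\infty}\lesssim\lambda$ and $\|E_y\|\lesssim1$.
\item[(iii)] $\Gamma_0(y,y)=m(y)+O(\lambda)$ and
$[\psi_y-b(y)e^{i\kappa(y)r}/4\pi r]_y\lesssim\lambda$.
\item[(iv)] If $\cK$ is the operator with kernel
$s\lambda^2\Gamma_0(x,w)^2\chi(w)^4$, then
$\|(1-\cK)^{-1}\|_{L^\infty\to L^\infty}\lesssim1$.
\end{enumerate}
\end{lemma}

At a fixed time $s>0$, the operators $D$ and $\delta$ and the
Ornstein--Uhlenbeck semigroup $P_t$ refer to the white noise $s^{-1/2}\xi_s$.
Let
\[
 K_w=\chi\,\E[D_wV|\mathcal F_s]\,\chi,\qquad
 J_w=\int_0^\infty e^{-t}P_tK_w\,dt ,
\]
where $D_wV$ is the derivative with respect to $\xi$ from
Lemma~\ref{lem:expand}. By \eqref{eq:rep},
\begin{equation}\label{eq:V}
\begin{gathered}
 dV_s=\int K_w\,\xi(ds,dw)+\chi(\E V)\chi\,ds,\qquad D_wV_s=\sqrt s\,K_w,\\
 V_s=s\chi(\E V)\chi+\sqrt s\,\delta(J).
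\end{gathered}
\end{equation}
Lemma~\ref{lem:expand} and Doob's inequality give the following bounds w.o.p.,
for all $s$ and $w$ at once:
\begin{equation}\label{eq:good}
\begin{gathered}
 V_s\text{ is local of size }\lambda^{1-\gamma},\qquad
 \E V\text{ is local of size }C\lambda^3,\\
 K_w-\lambda\chi(w)^2e_w\otimes e_w\text{ is centered at $w$ of size }
 \lambda^{2-\gamma}e^{-\dist(w,\supp\chi)/12}.
\end{gathered}
\end{equation}
At each fixed $s$, the last bound also holds for $J_w$, since $P_t$ is an
averaging operator. By \eqref{eq:chaos}, $w'\mapsto D_{w'}J_w$ has size
$\prec\lambda^2$ in the same sense, measured in $L^2(dw')$.

All random quantities below have moments bounded by powers of $1/\lambda$. We
may therefore discard the complement of an overwhelming event when computing
moments, and use $\prec$ under integrals over regions of polynomial volume.

Bounds on $\Gamma'$ that hold w.o.p.\ for each $x,y$ also hold for the suprema.
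Indeed, $\|e_x-e_{x'}\|\lesssim|x-x'|^{1/2}$, so a net of polynomial size
suffices in $B(12N)$. Moreover $\Gamma'(x,y)=-(\psi_x,\Sigma_sv_y)$. By
Lemma~\ref{lem:det}(i) and symmetry, $\Gamma'(x,\cdot)$ is thus negligible in
$L^2\cap L^\infty$ for $x\notin B(12N)$.

We put $\Lambda_*=\Lambda+\lambda^{1-\gamma}$ and
$\mathsf G(w,w')=\|e^{-|\cdot-w|/4}\cG_se^{-|\cdot-w'|/4}\|$.

\begin{lemma}\label{lem:basic}
Assume \eqref{eq:good} and $\Lambda\le1$. Then
\begin{gather}
 [v_y]_w\lesssim[e_y]_w+[\Gamma(\cdot,y)]_w\lesssim1,\qquad
 \int[v_y]_w^4\,dw\lesssim1+Q,\label{eq:b1}\\
 |(h,(\cG_s-\cG_0)h')|\lesssim
 \Lambda_*\|e^{|\cdot-w|/4}h\|\,\|e^{|\cdot-w|/4}h'\|,\label{eq:b2}\\
 \mathsf G(w,w')^2\lesssim e^{-|w-w'|/2}
 +\iint e^{-|x-w|/2-|x'-w'|/2}|\Gamma(x,x')|^2\,dx\,dx',\label{eq:b3}\\
 \|\cG_s\|\lesssim1/\eta_s,\qquad\|v_y\|^2\lesssim1/\eta_s.\label{eq:b4}
\end{gather}
\end{lemma}

\begin{proof}
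Let $T_s=(\cH_s+R_0-i\eta)^{-1}$. By a Neumann series around $a$, the operator
$T_s$ is local of size $C$, and $T_s-T_0$ is local of size $C\lambda^{1-\gamma}$.
We have
\begin{equation}\label{eq:T}
 \cG_s=T_s+T_sR_0\cG_s=T_s+T_sR_0T_s+T_s\Gamma_sT_s .
\end{equation}
The first form gives \eqref{eq:b1}, since
$\int|\Gamma_0(x,y)|^4dx\lesssim1$. The second form gives \eqref{eq:b3}. It also
gives \eqref{eq:b2}, because $\|T_sh\|_{L^1}\lesssim\|e^{|\cdot-w|/4}h\|$.

For $v=\cG_sh$, the imaginary part of $\ip v{(\cH_s-i\eta)v}$ gives
$\eta_s\|R_0v\|^2\lesssim|\ip vh|$. By \eqref{eq:T},
$\|v\|\lesssim\|h\|+\|R_0v\|$. Since $|\ip{v_y}{e_y}|=|\Gamma(y,y)|\lesssim1$,
we obtain \eqref{eq:b4}.
\end{proof}

The next lemma expresses the cancellation between the noise and the absorption.

\begin{lemma}\label{lem:ibp}
For $I\in\{J,K\}$ put
$\cE_I=\chi(\E V)\chi+\lambda^2R_0\chi^4mR_0-\int I_w\cG_sK_w\,dw$. Then
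\begin{gather}
 \Sigma_sv_y=\sqrt s\,\delta(Jv_y)+s\,\cE_Jv_y,\label{eq:static}\\
 d\Gamma_s(x,y)=-\int(v_x,K_wv_y)\,\xi(ds,dw)-(v_x,\cE_Kv_y)\,ds.\label{eq:ito}
\end{gather}
Under the assumptions of Lemma~\ref{lem:basic},
\begin{equation}\label{eq:E}
 (f,\cE_Ih)=-\lambda^2\int\chi^4\,\Gamma'(w,w)\,(R_0f)(R_0h)\,dw
 +O\Big(\lambda^{3-\gamma}\int[f]_w[h]_w\,dw\Big).
\end{equation}
In particular $|(f,\cE_Ih)|\lesssim\lambda^2\Lambda_*\int[f]_w[h]_w\,dw$.
\end{lemma}

\begin{proof}
We have $D_wv_y=-\sqrt s\,\cG_sK_wv_y$. So \eqref{eq:static} follows from
\eqref{eq:V} and the product rule \eqref{eq:prod}, and \eqref{eq:ito} is It\^o's
formula. By \eqref{eq:good} and \eqref{eq:b2}, the operator
\[
 I_w\cG_sK_w-\lambda^2\chi(w)^4\Gamma_s(w,w)\,e_w\otimes e_w
\]
is centered at $w$ of size $C\lambda^{3-\gamma}$. Finally,
$\Gamma_s(w,w)=m(w)+\Gamma'(w,w)+O(\lambda)$ by Lemma~\ref{lem:det}(iii).
\end{proof}

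\subsection{Propagation along the flow}

We say that the \emph{strong bounds} hold at time $s$ if $\Lambda\prec\lambda$
and $Q\prec1$. We say that the \emph{weak bounds} hold if
$\Lambda\prec\lambda^{1-\tau}$ and $Q\prec\lambda^{-\tau}$.

\begin{proposition}\label{prop:flow}
There is $\nu>0$ with the following property. If $s_0\le s_1$,
$\eta_{s_0}\le\lambda^{-\nu}\eta_{s_1}$ and the strong bounds hold at $s_0$,
then the weak bounds hold at $s_1$.
\end{proposition}

\begin{proof}
We stop the process when \eqref{eq:good} fails, when $\Lambda$ reaches
$\lambda^{1-\tau}$, or when $Q$ reaches $\lambda^{-\tau/2}$. Put
$dt=\lambda^2ds/\eta_s$. The total $t$-time is at most $\nu\log(1/\lambda)$.

By \eqref{eq:b4} and \eqref{eq:E}, the drift in \eqref{eq:ito} is
$O(\Lambda_*)\,dt$. By \eqref{eq:b1}, the bracket of the martingale is
$O(\lambda^2(1+Q))\,ds$. The Burkholder--Davis--Gundy inequality, a net and
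Gronwall's lemma give, up to the stopping time,
\begin{equation}\label{eq:flowL}
 \Lambda\prec\lambda^{1-\tau/4-C\nu}.
\end{equation}

Next we apply It\^o's formula to $Q_y=\int|\Gamma'(x,y)|^4dx$. There are three
terms.

\emph{The drift.} The function $R_0\cG_s\cE_Kv_y$ is
$O(\lambda^2\Lambda_*\eta_s^{-1})$ in $L^\infty$ and
$O(\lambda^2\Lambda_*\eta_s^{-3/2})$ in $L^2$. By H\"older's inequality it
contributes $O(Q^{3/4}\Lambda_*\eta^{-1/4})\,dt$. Here
$\Lambda_*\eta^{-1/4}\le1$.

\emph{The It\^o correction.} It is at most
$C\lambda^2\iint|\Gamma'(x,y)|^2[v_x]_w^2[v_y]_w^2\,dw\,dx\,ds$. By
\eqref{eq:b1}, \eqref{eq:b4} and the symmetry of $\Gamma$, the kernel
$[v_x]_w^2$ has integral $O(1/\eta_s)$ in each variable. Schur's test bounds
this term by $C(1+Q)\,dt$.

\emph{The martingale.} Its integrand is $-4\Re(h,K_wv_y)$, where $h=\cG_sR_0f$
and $f=(|\Gamma'|^2\overline{\Gamma'})(\cdot,y)$. We have
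$\|f\|^2\le\Lambda^2Q$ and $\|h\|\lesssim\|f\|/\eta_s$. Also
$[h]_w\lesssim\|f\|\eta_s^{-1/2}$ by \eqref{eq:T} and \eqref{eq:b4}. So the
bracket is at most
\[
 C\lambda^2\Big(\int[h]_w^4\,dw\Big)^{1/2}(1+Q)^{1/2}\,ds
 \lesssim\Lambda^2\eta^{-1/2}(1+Q)^{3/2}\,dt\lesssim\lambda^{\theta/4}\,dt .
\]
The martingale is therefore at most $1$ w.o.p.

Gronwall's lemma now gives $Q\prec\lambda^{-C\nu}$. The constants $C$ here and
in \eqref{eq:flowL} do not depend on $\nu$ or $\gamma$. If $C\nu<\tau/4$, then
w.o.p.\ the process is not stopped before $s_1$.
\end{proof}

\subsection{The diffusion inequality}

We fix $s$ and $y$, and write $v=v_y$ and $u=R_0v\in H^2$. Let $\varphi>0$ be
smooth and bounded. Let $\varrho\ge\ell$ be a $1$-Lipschitz function such that
$|\nabla^j\varphi|\le C\varphi\varrho^{-j}$ for $j\le4$. We put
$\sigma=\ell\varphi/\varrho$, and we denote by $\Err$ any term bounded by
\[
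 C\int\Big(\frac{\lambda^{1-2\tau}}\varrho+\frac{\ell^2}{\varrho^3}\Big)
 \varphi|v|^2+C\varphi(y).
\]

\begin{proposition}\label{prop:fick}
Assume the weak bounds, and let $\mathsf D=4\pi\kappa a^2/3$. Then w.o.p.
\begin{equation}\label{eq:fick}
 \int(\eta\varphi-\ell\,\mathsf D\Delta\varphi)|v|^2\le\Err+\mathsf Z .
\end{equation}
Here $\E\mathsf Z=0$. If $\|\varphi\|_{L^\infty}\le\lambda^{-C}$, then up to a
negligible term
\begin{equation}\label{eq:Z}
 \|\mathsf Z\|_p\lesssim\lambda^{1-\tau}\Big(\|\sigma\|_{L^\infty}
 +\Big\|\lambda^2\int\sigma^2|v|^2\Big\|_p^{1/2}\Big).
\end{equation}
\end{proposition}

\begin{proof}
The equation for $v$ can be written as
\begin{equation}\label{eq:S}
 av-u=S:=e_y+i\eta v-\Sigma_sv+\lambda^2R_0mu,
 \qquad\text{that is,}\qquad(-\Delta-\kappa^2)u=bS .
\end{equation}
Note that $[S]_w\lesssim\lambda^{1-\gamma}[v]_w+[e_y]_w$. Put
$j=\Im(\bar u\nabla u)$ and
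$\mathsf T_{ik}=\Re(\partial_i\bar u\,\partial_ku)$.

\emph{Step 1: conservation of mass.} Since $v=(1-\Delta)u$, we have
$\Im\ip{\varphi v}{av-u}=\int\nabla\varphi\cdot j$. On the other side,
\[
 -\Sigma_sv+\lambda^2R_0mu=-V_sv+\lambda^2R_0(1-s\chi^4)mu .
\]
The term $V_s$ enters $\Im\ip{\varphi v}S$ only through $[\varphi,V_s]$, which
gives $\Err$. The last term gives a nonnegative quantity, plus a commutator
$\lambda^2[R_0,\varphi]$ that is again $\Err$. Hence
\begin{equation}\label{eq:mass}
 \eta\int\varphi|v|^2\le\int\nabla\varphi\cdot j+\Err .
\end{equation}

\emph{Step 2: the collision term.} Let $A=A_1+A_2$, where
\begin{gather*}
 A_1=-i\big(\mathbf n\cdot\nabla+\tfrac12\dv\mathbf n\big),\qquad
 \mathbf n=\frac{4\pi\ell}\kappa\nabla\varphi,\\
 A_2=-\dv(\mathbf M\nabla\,\cdot),\qquad
 \mathbf M=\Big(\frac{4\pi\ell}\kappa\Big)^2
 \big(\nabla^2\varphi-\tfrac13\Delta\varphi\,\mathrm{Id}\big).
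\end{gather*}
The operator $A$ is symmetric. Its coefficients are $O(\sigma)$ and their
derivatives are $O(\sigma/\ell)$. In particular
$[Au]_w\lesssim\sigma(w)[v]_w$. We claim that
\begin{equation}\label{eq:collision}
 \Im\ip{Au}{(-\Delta-\kappa^2)u}
 =\frac{\Re\ip{Au}{\kappa u}}{4\pi\ell}-\mathsf Z+\Err,
\end{equation}
where $\mathsf Z=\sqrt s\,\Im\delta(F)$ and $F(w)=\ip{bAu}{J_wv}$.

The left side equals $\Im\ip{bAu}S$. The terms $e_y$ and $i\eta v$ of $S$ give
$\Err$, because $\eta\le\lambda^3$. Next, $bR_0m-mR_0b$ is local of size $C/N$,
and $R_0bu=u-R_0bS$. Hence
\[
 \lambda^2\Im\ip{bAu}{R_0mu}=\lambda^2\Im\ip{Au}{mu}+\Err .
\]
Since $\ip{Au}u$ is real, this is the main term of \eqref{eq:collision}.

It remains to treat $\Sigma_s$. By \eqref{eq:static} and \eqref{eq:prod},
\[
 \ip{bAu}{\Sigma_sv}=\sqrt s\,\delta(F)+s\ip{bAu}{\cE_Jv}
 -s\int\ip{\cG_sK_wv}{R_0AbJ_wv}\,dw .
\]
The second term is $\Err$ by \eqref{eq:E}. In the third term we replace $\cG_s$
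by $\cG_0$, using \eqref{eq:b2}. We replace $K_w$ and $J_w$ by their main parts,
using \eqref{eq:good}. We then freeze the coefficients of $A$ and $b$ at $w$,
and replace $\psi_w$ by the radial function of Lemma~\ref{lem:det}(iii). Each
replacement costs $O(\lambda^2\Lambda_*\sigma(w)[v]_w^2)$, which integrates to
$\Err$.

What is left is a multiple of the scalar product of a function radial about $w$
with $R_0A^we_w$, where $A^w$ is the frozen operator. This scalar product is
zero, because the symbol of $A^w$ is a sum of harmonic polynomials of degrees
one and two. This proves \eqref{eq:collision}.

\emph{Step 3: the two velocity moments.} Integration by parts gives
\begin{align*}
 \Im\ip{A_1u}{(-\Delta-\kappa^2)u}
 &=\int\nabla\mathbf n:\mathsf T
 +\Big(\tfrac12\mathbf n\cdot\nabla\kappa^2-\tfrac14\Delta\dv\mathbf n\Big)|u|^2\\
 &=4\pi\ell\int\kappa^{-1}\nabla^2\varphi:\mathsf T+\Err,\\
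 \Re\ip{A_1u}{\kappa u}&=4\pi\ell\int\nabla\varphi\cdot j,\\
 \Im\ip{A_2u}{(-\Delta-\kappa^2)u}
 &=O\Big(\int\big(|\nabla\mathbf M|+|\mathbf M|/N\big)(w)\,[v]_w^2\,dw\Big)=\Err,\\
 \frac{\Re\ip{A_2u}{\kappa u}}{4\pi\ell}
 &=4\pi\ell\int\kappa^{-1}
 \big(\nabla^2\varphi-\tfrac13\Delta\varphi\,\mathrm{Id}\big):\mathsf T+\Err .
\end{align*}
We used here that $\ell/N\le\lambda$. Inserting these identities in
\eqref{eq:collision} gives Fick's law,
\[
 \int\nabla\varphi\cdot j
 =\frac{4\pi\ell}3\int\kappa^{-1}\Delta\varphi\,|\nabla u|^2+\mathsf Z+\Err .
\]
By \eqref{eq:S} and one more integration by parts, we may replace $|\nabla u|^2$
by $\kappa^2|u|^2$, and then by $\kappa^2a^2|v|^2$, at the cost of $\Err$.
Together with \eqref{eq:mass}, this is \eqref{eq:fick}.

\emph{Step 4: the fluctuation.} We have $|F(w)|\lesssim\lambda\sigma(w)[v]_w^2$
and
\begin{equation}\label{eq:Dv}
 [D_{w'}v]_w\lesssim\lambda\,\mathsf G(w,w')[v]_{w'} .
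\end{equation}
The part of $DF$ in which $D$ falls on $J_w$ is smaller than the bound for $F$.
Hence
\[
 \int|F|^2+\iint|DF|^2\prec\lambda^2\int\sigma^2[v]_w^4\,dw
 +\lambda^4\iint\sigma(w)^2[v]_w^2\,\mathsf G(w,w')^2[v]_{w'}^2\,dw\,dw' .
\]
By \eqref{eq:b1}, \eqref{eq:b3} and the Cauchy--Schwarz inequality,
$\int\mathsf G(w,w')^2[v]_{w'}^2\,dw'\lesssim1+Q$. Meyer's inequality
\eqref{eq:meyer} now gives \eqref{eq:Z}.
\end{proof}

We apply this inequality with two choices of $\varphi$. From now on we put
$\ell_1=\lambda^{-\gamma}\ell$.

\begin{corollary}\label{cor:profile}
Assume the weak bounds. Then $\int_{|x-y|>\lambda^{-\gamma}L}|v_y|^2$ is
negligible. Moreover, for every $x_0$ and every fixed $C$,
\begin{equation}\label{eq:profile}
 \lambda^2\int_{B(x_0,C\ell_1)}[v_y]_w^2\,dw\prec\lambda^{-2\gamma}
 \Big(\big(1+|x_0-y|/\ell_1\big)^{-1/2}+\lambda^{1-\tau}\Big).
\end{equation}
\end{corollary}

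\begin{proof}
First take $\varrho=C_1L$ and
\[
 \varphi=\frac\Phi{1+\lambda^n\Phi},\qquad
 \Phi=\exp\sqrt{1+|x-y|^2/\varrho^2}.
\]
We have $\lambda^{1-2\tau}/L\ll\eta$ and $\ell^2/L^3\ll\eta$. For large $C_1$,
the term $\eta\varphi$ therefore absorbs all other integrals in \eqref{eq:fick}.
Taking expectations gives $\eta\,\E\int\varphi|v|^2\lesssim1$. Since $n$ is
arbitrary, the first claim follows from Markov's inequality.

Next take $\varrho=(\ell_1^2+|x-x_0|^2)^{1/2}$ and
$\varphi=(\ell_1/\varrho)^{1/2}$. Then $-\Delta\varphi\ge\varphi/(4\varrho^2)$.
Also $\ell^2/\varrho^3\le\lambda^\gamma\ell/\varrho^2$, and
\[
 \frac{\lambda^{1-2\tau}}\varrho\le\lambda^{1-2\tau}(\eta\ell)^{-1/2}
 \Big(\eta+\frac\ell{\varrho^2}\Big)
 =\lambda^{\theta/2-2\tau}\Big(\eta+\frac\ell{\varrho^2}\Big).
\]
Thus $I=\int(\eta+\ell/\varrho^2)\varphi|v|^2$ satisfies
$I\lesssim\varphi(y)+|\mathsf Z|$ w.o.p. Since $\sigma\le1$ and
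$\lambda^2\sigma^2\le\ell\varphi/\varrho^2$, estimate \eqref{eq:Z} gives
\[
 \|I\|_p\lesssim\varphi(y)+\lambda^{1-\tau}\big(1+\|I\|_p^{1/2}\big).
\]
Hence $I\prec\varphi(y)+\lambda^{1-\tau}$, which implies \eqref{eq:profile}.
\end{proof}

\subsection{Improvement of the a priori bounds}

\begin{proposition}\label{prop:improve}
The weak bounds at time $s$ imply the strong bounds at time $s$.
\end{proposition}

\begin{proof}
Fix $y$. By \eqref{eq:static} and the identity
$\Gamma'(x,y)=-(\psi_x,\Sigma_sv)$,
\begin{equation}\label{eq:split}
 \Gamma'(\cdot,y)=-\sqrt s\,\mathsf X-s\mathsf Y,\qquad
 \mathsf X(x)=\delta\big((\psi_x,Jv)\big),\qquad
 \mathsf Y(x)=(\psi_x,\cE_Jv).
\end{equation}
Equivalently, $\mathsf Y=R_0\cG_0\cE_Jv$.

\emph{Step 1: the bound on $Q$.} Tile $\R^3$ by cubes $\Box$ of side $\ell_1$,
and let $n\Box$ denote the concentric cube of side $n\ell_1$. By
Corollary~\ref{cor:profile} and $\Lambda\le1$, the cubes at distance more than
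$\lambda^{-\gamma}L$ from $y$ give a negligible total contribution. For the
other cubes put
\[
 t_\Box=(1+\dist(y,\Box)/\ell_1)^{-1/2},\qquad
 q_\Box=\big\|\,\|\Gamma'(\cdot,y)\|_{L^4(\Box)}\big\|_p^2 ,
\]
where $p\ge4$. Then $t_\Box\gtrsim\lambda^{1/2}$, and
$\sum t_\Box^2\lesssim(L/\ell)^2=\lambda^{-2+\theta}$. By \eqref{eq:profile},
\begin{equation}\label{eq:cell}
 \int_{5\Box}[v]_w^2\,dw\prec\lambda^{-2-2\gamma}t_\Box .
\end{equation}

By Lemma~\ref{lem:det}(i), only the restriction of $\cE_Jv$ to $3\Box$ affects
$\mathsf Y$ on $\Box$, up to a negligible error. By \eqref{eq:E} and
\eqref{eq:cell}, this restriction has norm
$\prec\lambda^{2-\tau-\gamma}t_\Box^{1/2}$. Lemma~\ref{lem:det}(i) then gives
\[
 \|\mathsf Y\|_{L^2(\Box)}\prec\lambda^{-\tau-\gamma}t_\Box^{1/2},\qquad
 \|\mathsf Y\|_{L^\infty(\Box)}\prec\lambda^{1-\tau-\gamma}t_\Box^{1/2}.
\]
Hence $\|\mathsf Y\|_{L^4(\Box)}^2\prec\lambda^{1-2\tau-2\gamma}t_\Box$.

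In $\mathsf X$ we may likewise restrict the integration to $w\in3\Box$. We
condition on the noise outside $3\Box$ and apply \eqref{eq:meyer} with values in
$L^4(\Box)$. By \eqref{eq:Dv}, the square of the square function at $x$ is
\[
 \prec\lambda^2\int_{3\Box}[\psi_x]_w^2\,h(w)\,dw,\qquad
 h(w)=[v]_w^2+\lambda^2\int_{3\Box}\mathsf G(w,w')^2[v]_{w'}^2\,dw' .
\]
By \eqref{eq:b3} and \eqref{eq:profile}, the symmetric kernel
$\lambda^2\mathsf G^2$ has row integrals $\prec\lambda^{-2\gamma}$ on $3\Box$.
Schur's test gives
\[
 \|h\|_{L^r(3\Box)}\prec\lambda^{-2\gamma}\big\|[v]^2\big\|_{L^r(3\Box)}
 \qquad\text{for }r=1,2.
\]
Split the kernel $[\psi_x]_w^2$ at the distance
$|x-w|=r_0:=\lambda^{-2+\theta/10}$. By Lemma~\ref{lem:det}(ii) and
\eqref{eq:b1} at $s=0$, the near part has integral $O(r_0)$ in each variable.
The far part has norm $O(r_0^{-1/2})$ in $L^2(dx)$. Therefore
\[
 \Big\|\lambda^2\int_{3\Box}[\psi_x]_w^2\,h(w)\,dw\Big\|_{L^2(dx)}
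 \lesssim\lambda^{\theta/10}\|h\|_{L^2(3\Box)}
 +\lambda^{3-\theta/20}\|h\|_{L^1(3\Box)} .
\]
Put $q^0_\Box=\|\Gamma_0(\cdot,y)\|_{L^4(\Box)}^2+\one_{y\in\Box}$, so that
$\sum(q_\Box^0)^2\lesssim1$. Using \eqref{eq:b1} and \eqref{eq:cell}, we obtain,
up to negligible terms,
\[
 q_\Box\lesssim\lambda^{-C\gamma}\Big(\lambda^{1-\theta/20}t_\Box
 +\lambda^{\theta/10}\sum_{\Box'\subset5\Box}(q_{\Box'}+q^0_{\Box'})\Big).
\]
Take $\gamma$ small compared with $\theta$, and sum the squares. The terms
$q_{\Box'}$ are absorbed on the left, and
$\lambda^{2-\theta/10}\sum t_\Box^2\lesssim\lambda^{9\theta/10}$. Hence
$\sum q_\Box^2\lesssim1$. Since $p$ is arbitrary, $Q\prec1$.

\emph{Step 2: the bound on $\Lambda$.} We have
$|D_w\Gamma(x,y)|\lesssim\lambda[v_x]_w[v_y]_w$. By Step~1 and the Poincar\'e
inequality,
\begin{equation}\label{eq:conc}
 \Gamma(x,y)-\E\Gamma(x,y)\prec\lambda .
\end{equation}
It remains to estimate the mean. Put $d(w)=\E\Gamma'(w,w)$, which is a bounded
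function. Lemma~\ref{lem:det}(i) and \eqref{eq:profile} give
$\int[\psi_x]_w[v_y]_w\,dw\prec\ell$. We take expectations in \eqref{eq:split}
and use \eqref{eq:E} and \eqref{eq:conc}. This gives
\begin{equation}\label{eq:mean}
 \E\Gamma'(x,y)=s\lambda^2\int\chi^4\,\Gamma_0(x,w)\,d(w)\,
 \E\Gamma(w,y)\,dw+O(\lambda^{1-\gamma}).
\end{equation}
Since $\E\mathsf X=0$, we also have
\[
 \|\E\Gamma'(\cdot,y)\|\le\E\|\mathsf Y\|\lesssim\lambda^{1-2\tau}\eta^{-1/2}.
\]
So replacing $\E\Gamma(w,y)$ by $\Gamma_0(w,y)$ in \eqref{eq:mean} costs
$O(\lambda^{\theta/2-2\tau}\|d\|_{L^\infty})$. Setting $x=y$, we find
\[
 (1-\cK)d=O(\lambda^{1-\gamma})+o(1)\|d\|_{L^\infty}.
\]
By Lemma~\ref{lem:det}(iv), $\|d\|_{L^\infty}\lesssim\lambda^{1-\gamma}$. Then
\eqref{eq:mean} gives $\E\Gamma'(x,y)=O(\lambda^{1-\gamma})$ for all $x,y$.
Together with \eqref{eq:conc}, this proves $\Lambda\prec\lambda$.
\end{proof}

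\begin{proof}[Proof of Theorem~\ref{thm:range}]
At $s=0$ we have $\Lambda=Q=0$. We apply Propositions~\ref{prop:flow}
and~\ref{prop:improve} alternately. We reach $s=1$ after at most $2/\nu+2$
steps, a number that does not depend on $\lambda$. So
Corollary~\ref{cor:profile} holds at $s=1$. Finally, by the transpose of
\eqref{eq:T},
\[
 \cG h=T_1h+\int(T_1h)(y')\,v_{y'}\,dy' .
\]
Since $T_1$ is local, the theorem follows.
\end{proof}

\section{Essential self-adjointness}\label{sec:sa}

We now combine Lemma~\ref{lem:expand} and Theorem~\ref{thm:range} on a sequence
of dyadic shells.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By the symmetry of the noise we may take $g>0$. The operator is real. By
Lemma~\ref{lem:local}(i), it therefore suffices to show that almost surely every
$u_*\in L^2\cap\cD_{\rm loc}$ with $(H_g+U)u_*=iu_*$ vanishes.

\emph{Step 1: rescaling.} For a large integer $n$ put
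\[
 k=2^{n\alpha/2},\qquad\lambda=gk^{-1/2},\qquad N=2^nk,\qquad\mu=k^{-2},\qquad
 \theta=\tfrac12\min(1,4/\alpha-1).
\]
Then $\mu\asymp\lambda^4$ and
$N\asymp\lambda^{-2-4/\alpha}\gtrsim\lambda^{-3-2\theta}$. This is where we use
$\alpha<4$. By Lemma~\ref{lem:local}(ii), $u=u_*(\cdot/k)$ satisfies
\[
 (1+H_\lambda)u=(\tilde b+i\mu)u,\qquad\tilde b=1-d_k-k^{-2}U(\cdot/k).
\]
The real function $\tilde b$ is $O(1)$ on $B(20N)$. By the assumptions on $U$,
there is a function $\kappa$ satisfying \eqref{eq:kappa} such that $b=\tilde b$
for $N\le|x|\le8N$.

Let $v=\one_{B(20N)}(\tilde b+i\mu)u$. Let $\cH^\natural=a-R_0+\chi V\chi$,
which is self-adjoint, and let $G=(\cH^\natural-i\eta)^{-1}$. We work on the
overwhelming event on which \eqref{eq:good}, Lemma~\ref{lem:expand}(iii) and
Theorem~\ref{thm:range} hold, the last one for all $y\in B(9N)$ and with
$\gamma=\theta/4$. This event does not depend on $u$. On it,
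\begin{equation}\label{eq:approx}
 \cH^\natural v=av-u+O(\lambda^5\|u\|)\qquad\text{in }L^2(B(9N)).
\end{equation}

\emph{Step 2: the flux.} Let $\varphi$ be a smooth cutoff with
$0\le\varphi\le1$, equal to $1$ on $B(4N)$, supported in $B(5N)$, and with
$|\nabla\varphi|\lesssim1/N$. Pair \eqref{eq:approx} with $\varphi v$ and take
imaginary parts. This gives
\begin{equation}\label{eq:flux}
 \mu\int\varphi|u|^2\le|\ip v{[\cH^\natural,\varphi]v}|+C\lambda^5\|u\|^2 .
\end{equation}

\emph{Step 3: the diffusive bound on the flux.} Let $S=\{2N\le|x|\le7N\}$ and
$S'=\{3N\le|x|\le6N\}$. The operator $\cH-\cH^\natural$ is exponentially small
on functions supported in $B(9N)$. By Theorem~\ref{thm:range} and the resolvent
identity, $(G-\cG)\one_S$ is negligible. Hence, up to a negligible operator,
$G\one_S$ does not connect points at distance more than $\lambda^{-3}$.

Decompose $\R^3$ into cubes of side $\lambda^{-3}$. Only neighboring cubes
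interact, and on these $\varphi$ oscillates by $O(\lambda^{-3}/N)$. Since
$\|G\|\le1/\eta$, we get
\begin{equation}\label{eq:comm}
 \|[\varphi,G]\one_S\|\lesssim\frac{\lambda^{-3}}{N\eta}
 \lesssim\frac{\lambda^{2\theta}}\eta .
\end{equation}

Put $h=\one_S(\cH^\natural-i\eta)v$. On $S$ we have $av-u=i\mu au$. So
\eqref{eq:approx} gives $\|h\|\lesssim\eta\|u\|$. By transposition,
$\one_{S'}G\one_{S^c}$ is negligible. Hence $v=Gh$ on $S'$, up to a negligible
multiple of $\|u\|$. The commutator $[\cH^\natural,\varphi]$ lives in $S'$, up
to exponentially small terms. Thus, with a negligible error,
\[
 \ip v{[\cH^\natural,\varphi]v}=\ip h{G^*[\cH^\natural,\varphi]Gh}
 =\ip h{G^*(\cH^\natural-i\eta)\,[\varphi,G]h}.
\]
The operator $G^*(\cH^\natural-i\eta)$ is unitary. By \eqref{eq:comm}, the last
expression is $O(\eta\lambda^{2\theta}\|u\|^2)=O(\lambda^{4+\theta}\|u\|^2)$.

We insert this in \eqref{eq:flux}, divide by $\mu\asymp\lambda^4$ and undo the
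scaling. With overwhelming probability, every $u_*$ as above satisfies
\[
 \int_{B(2^n)}|u_*|^2\le C\lambda^\theta\int_{\R^3}|u_*|^2 .
\]
By the Borel--Cantelli lemma, this holds almost surely for all large $n$.
Letting $n\to\infty$ gives $u_*=0$.
\end{proof}

\appendix
\section{Appendix}

\subsection{Paraproducts and Gaussian calculus}\label{app:tools}

\begin{lemma}\label{lem:product}
For smooth $F$, the product $F(X_\eps,Y_\eps)Z_\eps$ converges in
$\cC^{-3/5}_{\rm loc}$, and the limit is linear in $F$. Its norm on a unit ball
is bounded by the $C^3$ norm of $F$ on the local range of $(X,Y)$, times a
polynomial in the local norms of Proposition~\ref{prop:noise}.
\end{lemma}

\begin{proof}
We use the paralinearization and commutator lemmas of \cite[Section 2]{GIP},
after a smooth localization. By the first, $F(X,Y)$ is the paraproduct of
$\partial_1F(X,Y)$ with $X$, plus an element of $\cC^{1-2\gamma}$. By the
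second, the resonant product of this paraproduct with $Z$ is
$\partial_1F(X,Y)(X\circ Z)$, plus an element of $\cC^{1/2-3\gamma}$. All the
other terms are continuous by Bony's estimates.
\end{proof}

The product $F(X,Y)Z'$ is classical. We also use the following facts from
Malliavin calculus \cite{Nu}. For a random variable $G$ and a random field $F$,
\begin{equation}\label{eq:prod}
 G\,\delta(F)=\delta(GF)+\int F(w)D_wG\,dw,\qquad\E\,\delta(F)=0 .
\end{equation}
The Ornstein--Uhlenbeck and Clark--Ocone representations are
\begin{equation}\label{eq:rep}
 G-\E G=\delta\Big(\int_0^\infty e^{-t}P_tDG\,dt\Big),\qquad
 d\,\E[G|\mathcal F_s]=\int\E[D_wG|\mathcal F_s]\,\xi(ds,dw).
\end{equation}
The Poincar\'e inequality is
$\|G-\E G\|_p\lesssim_p\|\,\|DG\|_{L^2(dw)}\|_p$ for $2\le p<\infty$. If $G$ is
a Hilbert space valued polynomial of bounded degree, hypercontractivity gives
\begin{equation}\label{eq:chaos}
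 \|\,\|DG\|_{L^2(dw)}\|_p\lesssim_p\|G-\E G\|_2 .
\end{equation}

Finally, let $E=\mathbb C$ or let $E$ be an $L^4$ space. For $1<p<\infty$,
Meyer's inequality states that
\begin{equation}\label{eq:meyer}
 \|\delta(F)\|_{L^p(\Omega;E)}\lesssim_p
 \Big\|\Big(\int|F(w)|^2dw+\iint|D_{w'}F(w)|^2dw\,dw'\Big)^{1/2}
 \Big\|_{L^p(\Omega;E)} .
\end{equation}
The vector valued case is the boundedness of the divergence in UMD spaces; see
\cite{Ma} and \cite[Section 4]{PV}. If $F(w)=0$ outside a set $B$, we can
condition on the noise outside $B$. Then $w'$ may be restricted to $B$ in
\eqref{eq:meyer}.

\subsection{The averaged resolvent}\label{app:wkb}

\begin{proof}[Proof of Lemma~\ref{lem:det}]
The proof of \eqref{eq:b4} at $s=0$ gives $\|\cG_0\|\lesssim\ell$. Conjugation
by $e^\zeta$ changes $\cH_0$ by $O(c/\ell)$. This proves the first bound in (i).

\emph{A parametrix.} Let $\tilde\kappa^2=\kappa^2+\lambda^2/4\pi$, and let
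$\mathsf S(x,y)$ be the distance for the metric $\tilde\kappa^2|dx|^2$. After
rescaling by $N$ this metric has bounded derivatives, and the squared distance
is smooth near the diagonal. Hence for $r\le c'N$,
\[
 |\nabla_x\mathsf S|=\tilde\kappa(x),\qquad
 \big|\partial_x^\beta\big(\mathsf S-\tilde\kappa(y)r\big)\big|
 \lesssim r^{2-|\beta|}/N\quad(|\beta|\le2).
\]
Let $P_y(x)=e^{i\mathsf S-r/(8\pi\ell)}/4\pi r$, cut off smoothly at
$r\approx c'N$. Away from $y$ and from the cutoff,
\[
 \frac{(\Delta+\kappa^2+\lambda^2m)P_y}{P_y}
 =i\Big(\Delta\mathsf S-\frac{2\partial_r\mathsf S}r\Big)
 +\frac{i\lambda^2}{4\pi}(\kappa-\partial_r\mathsf S)+\frac{\lambda^4}{64\pi^2}
 =O\big(\lambda^3(1+r/\ell)\big).
\]
Write $\|f\|_*=\|e^{cr/\ell}f\|$. Then $\|P_y\|_*\lesssim\lambda^{-1}$, and
\[
 P_y-R_0bP_y=e_y+R_0(\lambda^2mP_y+f),\qquad\|f\|_*\lesssim\lambda^2 .
\]
It follows that $(\cH_0-i\eta)bP_y=e_y+h$, where
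\[
 h=R_0f+\lambda^2R_0m(P_y-R_0bP_y)-i\eta bP_y,\qquad\|h\|_*\lesssim\lambda^2 .
\]
Thus $\psi_y=bP_y-\cG_0h$ with $\|\cG_0h\|_*\lesssim1$. This completes (i).

\emph{Pointwise bounds.} By (i), $|(R_0\cG_0h)(x)|=|(\psi_x,h)|\lesssim\lambda$.
Hence
\[
 \Gamma_0(\cdot,y)=P_y-e_y+E_y,\qquad E_y=-R_0(\lambda^2mP_y+f)-R_0\cG_0h,
\]
and $E_y$ satisfies the bounds in (ii). The function $P_y-e_y$ is
$O((1+r)^{-1})$, and it tends to $m(y)+O(\lambda^2)$ as $x\to y$. Moreover
$[\cG_0h]_y\lesssim\lambda$ by \eqref{eq:T}. This proves (ii) and (iii).

\emph{Stability.} We have
$\|\Gamma_0(x,\cdot)^2-P_x^2\|_{L^1}\lesssim\lambda^{-1}$. So, up to an operator
of norm $O(\lambda)$ on $L^\infty$, we may replace $\Gamma_0$ by $P$ in $\cK$.
In particular $\|\cK\|\lesssim1$. The kernel of $\cK^2$ is then a bounded
multiple of
\[
 \lambda^4\int\frac{e^{2i(\mathsf S(x,w)+\mathsf S(w,y))}\,
 e^{-(r_1+r_2)/(4\pi\ell)}}{r_1^2r_2^2}\,\chi(w)^4\,dw ,
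\]
where $w-x=r_1\omega_1$ and $w-y=r_2\omega_2$ with unit vectors $\omega_i$.

Insert a smooth cutoff to the region $\eps\le r_i/\ell\le1/\eps$,
$|\omega_1+\omega_2|\ge\eps$. The complement contributes $O(\eps)$ to the
$L^1(dy)$ norm. Inside the region, the gradient of the phase is
$2\tilde\kappa(w)(\omega_1+\omega_2)+O(\lambda/\eps)$ and its Hessian is
$O(1/(\eps\ell))$. One integration by parts gives a contribution $C_\eps/\ell$.
Hence $\|\cK^2\|\to0$ as $\lambda\to0$. Since
$(1-\cK)^{-1}=(1+\cK)(1-\cK^2)^{-1}$, this proves (iv).
\end{proof}

\end{document}
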